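\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\title[Steady bores with critical layers]{Steady bores and solitary waves with multiple critical layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the steady gravity water-wave problem for a homogeneous fluid has bores: smooth solutions whose surface passes monotonically from one depth to another, with no loss of energy. This is impossible for flows without critical layers. The bores have a real-analytic vorticity distribution, any prescribed number of critical layers, and any ratio of depths less than two. The same construction gives solitary waves of large amplitude and subcritical speed, including waves of depression. We modulate a continuum of conjugate streams, and cancel the resulting wave trains by adjusting the vorticity on the streamlines that turn back.
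\end{abstract}
\maketitle

\section{Introduction}

Our subject is the steady two-dimensional motion of water under gravity, above a flat bed. The water is inviscid and incompressible, and there is no surface tension. Both the density and the gravitational acceleration are set to one. In a frame where the flow is stationary, the fluid occupies
\[
\Omega_\eta=\{(x,y):0<y<\eta(x)\}
\]
and has velocity $(-\psi_y,\psi_x)$. As in \cite{Varholm}, the vorticity must be a single function of the stream function $\psi$ throughout the fluid, even where the flow reverses. The equations are
\begin{equation}\label{eq:ww}
\begin{aligned}
\Delta\psi+\gamma(\psi)&=0 &&\text{in }\Omega_\eta,\\
\tfrac12|\nabla\psi|^2+\eta=Q,\quad \psi&=0 &&\text{on }y=\eta(x),\\
\psi&=m &&\text{on }y=0,
\end{aligned}
\end{equation}
where $\gamma$ is the \emph{vorticity distribution}, $m$ is the flux and $Q$ is the Bernoulli constant. We write $\Gamma(t)=\int_0^t\gamma$, and likewise when $\gamma$ carries an index. A solution of \eqref{eq:ww} solves the Euler equations with pressure $Q-y-\frac12|\nabla\psi|^2-\Gamma(\psi)$.

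A \emph{stream} of depth $d$ is a solution with $\eta\equiv d$ and $\psi=U(y)$. Its \emph{critical levels} are the zeros of $U'$. A general solution has $N$ \emph{critical layers} if $\psi_y$ has exactly $N$ zeros on every vertical line, all simple. A non-flat solution that tends to one stream as $|x|\to\infty$ is a \emph{solitary wave}. One that tends to streams of different depths as $x\to\pm\infty$ is a \emph{bore}.

There is a classical obstruction to bores. The flow force
\[
\int_0^{\eta}\big(\tfrac12\psi_y^2-\tfrac12\psi_x^2-\Gamma(\psi)+Q-y\big)\,dy
\]
does not depend on $x$. For a stream without critical levels it equals $f(Q-d)$, where
\[
f(E)=\Big|\int_0^m\sqrt{2(E-\Gamma(t))}\,dt\Big|+\tfrac12(Q-E)^2,
\]
and $Q-d$ is a critical point of $f$. Since $f'$ is strictly convex, $f$ cannot take the same value at two critical points. No bore can therefore join two such streams.

We show that critical layers remove this obstruction. Given $N\ge1$ and depths $d_1<d_2<2d_1$, there is a real-analytic $\gamma$ for which \eqref{eq:ww} has a strictly monotone bore from $d_1$ to $d_2$ with $N$ critical layers. Moreover, every stream with one or two critical levels, and no stagnation on its boundary, is a limit of end states of bores of a fixed height. The corresponding statements hold for solitary waves of depression.

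\subsection{Previous work}
Rayleigh \cite{Rayleigh} observed that a bore between uniform streams must lose energy. Benjamin and Lighthill \cite{BL} developed this into a theory based on flux, Bernoulli constant and flow force, and Keady and Norbury \cite{KN} treated conjugate streams with vorticity. The absence of bores has since become a tool in global bifurcation, where it gives compactness for solitary waves. See \cite{CWW1} for stratified flows without stagnation, and \cite{HW} for constant vorticity with stagnation allowed. Bores do exist on the interface between two fluids under a rigid lid \cite{AT,CWW2}, and fronts can be forced by a surface pressure \cite{CWZ2}. To our knowledge, no solution of \eqref{eq:ww} was known to be a bore.

Periodic waves with a critical layer were constructed by Wahl\'en \cite{Wahlen}, and with several by Ehrnstr\"om, Escher and Wahl\'en \cite{EEW}. Global bifurcation was carried out for constant vorticity in \cite{CSV}, for analytic vorticity by Varholm \cite{Varholm}, and for general vorticity by Wahl\'en and Weber \cite{WW}. For closed loops of such waves, see \cite{FMW}. Small bounded waves on streams with critical levels are studied in \cite{KL}.

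Less is known about solitary waves. In the absence of critical layers, Kozlov, Lokharu and Wheeler \cite{KLW} proved that all of them are supercritical waves of elevation. The solitary waves with stagnation points in \cite{KKL,HW,CWZ1} also belong to supercritical streams. A stream with a critical level is never supercritical, as we recall in Lemma \ref{lem:spectrum}. It carries linear periodic waves, so a long wave on it should be followed by a small wave train, as in \cite{Beale,Lombardi}. The main difficulty below is to make this train vanish exactly. Exceptional solitary waves of this kind are called embedded solitons \cite{YMK}.

Two ideas are borrowed. Prescribing a wave and solving an Abel equation for the trapped particles is the method of Bernstein, Greene and Kruskal \cite{BGK} in plasma physics. Changing the vorticity in a thin layer around a critical level was used by Lin and Zeng \cite{LZ} to construct periodic flows near Couette flow. We also use the flattening and the $\mc T$-isomorphism of \cite{EEW,Varholm}.

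\subsection{Plan for this article}
Section \ref{sec:form} introduces the families of streams on which the construction rests, and Section \ref{sec:examples} shows that they exist. The main results, Theorem \ref{thm:main} and Corollary \ref{cor:main}, are stated in Section \ref{sec:main}, where existence is proved. The central step is Proposition \ref{prop:adjoint}. It shows that finitely many changes of the vorticity control all the wave trains. Section \ref{sec:prop} proves that the surfaces are monotone.

\section{Formulation}\label{sec:form}

We start from streams that have different depths but the same flux and Bernoulli constant.

\begin{assumption}[Conjugate family]\label{ass:family}
There are $\gamma_0\in C_c^\infty(\R)$, constants $m$ and $Q$, and a smooth family $U(\cdot\,;d)$ of streams for these data, with depths $d\in[d_1,d_2]$, where $0<d_1<d_2$. The derivative $U'$ does not vanish at $y=0$ or $y=d$, and has $N\ge1$ zeros in between.
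\end{assumption}

These streams satisfy
\begin{equation}\label{eq:energy}
\tfrac12(U')^2+\Gamma_0(U)=Q-d .
\end{equation}
The zeros of $U'$ are simple, since $U$ is not constant. Replacing $\psi$ by $-\psi$ if necessary, we assume that $N_+\ge1$ of them are maxima. All maxima have a common value $M_+(d)$, and all interior minima, if there are any, have a common value $M_-(d)$. Here $\pm\gamma_0(M_\pm)>0$ and $M_\pm'=-1/\gamma_0(M_\pm)$. Thus the range of $U$ shrinks as the depth grows.

We shall use the Abel transform
\[
\mc Ah(E)=\int_{-\infty}^E\frac{h(s)}{\sqrt{E-s}}\,ds .
\]
It is a bijection of the smooth functions that vanish to the left of a given point, with inverse $f\mapsto\pi^{-1}\mc Af'$.

\begin{lemma}[Abel inversion]\label{lem:abel}
For each $f\in C^\infty([d_1,d_2])$ there is a $\gamma_1\in C_c^\infty(\R)$ such that
\[
\int_0^d\gamma_1(U)\,\partial_dU\,dy=f(d),\qquad d\in[d_1,d_2].
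\]
\end{lemma}
\begin{proof}
The left side is the derivative of $\int_0^d\Gamma_1(U)\,dy$ with respect to $d$. Choose $t_0<M_+(d_2)$ so close to $M_+(d_2)$ that $t_0>\max(0,m)$ and $\gamma_0>0$ on $[t_0,M_+(d_1)]$. If $\Gamma_1$ vanishes below $t_0$, then \eqref{eq:energy} gives
\[
\int_0^d\Gamma_1(U)\,dy=\sqrt2N_+\,\mc Ah(Q-d),\qquad h(\Gamma_0(t))=\frac{\Gamma_1(t)}{\gamma_0(t)}\quad(t\ge t_0).
\]
Extend a primitive of $f$, as a function of $E=Q-d$, so that it vanishes for $E\le\Gamma_0(t_0)$, and invert $\mc A$. This determines $\Gamma_1$ up to $M_+(d_1)$. Beyond that point we take any smooth extension with compact support.
\end{proof}

\subsection{Linearization around a stream}
Linear waves on $U$ are governed by the Sturm--Liouville problem
\begin{equation}\label{eq:SL}
-e''-\gamma_0'(U)e=\mu e,\qquad e(0)=0,\qquad e'(d)=\sigma e(d),\qquad \sigma=\frac{1+U'U''}{(U')^2}\Big|_{y=d}.
\end{equation}
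An eigenvalue $\mu=-k^2<0$ gives a periodic wave with wavenumber $k$. A stream with such an eigenvalue is \emph{subcritical}.

\begin{lemma}[Spectrum]\label{lem:spectrum}
Every stream with an interior critical level and $U'(d)\neq0$ is subcritical. Under Assumption \ref{ass:family}, zero is an eigenvalue of \eqref{eq:SL} with eigenfunction $\partial_dU$. The number $n$ of negative eigenvalues is independent of $d$, and $1\le n\le N$.
\end{lemma}
\begin{proof}
Take the function that equals $U'$ above the highest critical level and vanishes below it. The quadratic form of \eqref{eq:SL} has the value $(U'U''-\sigma(U')^2)|_{y=d}=-1$ on this function, which proves the first claim.

Differentiating the equations for the streams shows that $\partial_dU$ solves \eqref{eq:SL} with $\mu=0$. It equals $-U'(d)\ne0$ at $y=d$. Eigenvalues are simple, so none can cross zero as $d$ varies. By Sturm's theorem, $n$ is the number of zeros of $\partial_dU$ in $(0,d)$. These zeros, together with the one at $y=0$, are separated by zeros of the independent solution $U'$. Hence $n\le N$.
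\end{proof}

Let $e_0=\partial_dU/\|\partial_dU\|_{L^2}$, and let $e_1,\dots,e_n$ be normalized eigenfunctions for the negative eigenvalues $-k_l^2$. All of these depend smoothly on $d$. We write $\Sigma_+(e)$ and $\Sigma_-(e)$ for the sum of the values of a function $e$ at the maxima and at the interior minima of $U$, respectively.

\begin{assumption}[Controllability]\label{ass:control}
There is a $d_0\in(d_1,d_2)$ at which, for each $l=1,\dots,n$, at least one of $\Sigma_+(e_l)$ and $\Sigma_-(e_l)$ is nonzero.
\end{assumption}

This is automatic if $N\le2$. Each sum then has at most one term, while $e_l$ has at most $N-1$ zeros in $(0,d)$.

\section{Explicit examples}\label{sec:examples}

\subsection{Any number of critical levels}
Fix $N\ge1$ and $Q>0$, and define an odd function $\gamma_0$ by
\[
\gamma_0(P(w))=\frac{w}{P'(w)},\qquad P(w)=\frac{1}{N\pi}\Big(Qw-\frac{w^3}{3}\Big),\qquad |w|<\sqrt Q .
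\]
We only need $\gamma_0$ on a compact interval, and we cut it off outside this interval.

\begin{proposition}[Trochoidal streams]\label{prop:trochoid}
Assumptions \ref{ass:family} and \ref{ass:control} hold for this $\gamma_0$, with $m=0$, whenever $Q/2<d_1<d_2<Q$.
\end{proposition}
\begin{proof}
Put $\lambda=\sqrt{2(Q-d)}<\sqrt Q$, and define $U$ parametrically by
\[
U=P(\lambda\sin\theta),\qquad y=d-\int_0^\theta P'(\lambda\sin\vartheta)\,d\vartheta,\qquad 0\le\theta\le N\pi .
\]
Then $U'=-\lambda\cos\theta$ and $U''=-\gamma_0(U)$. At $\theta=N\pi$ we have $U=0$, and the integral equals $Q-\lambda^2/2=d$. This proves Assumption \ref{ass:family}.

Let $p=d/N$. The critical levels are $y_j=(j-\frac12)p$. On each cell $[(j-1)p,jp]$ the potential $\gamma_0'(U)$ is even about $y_j$, and it is the same on every cell. An eigenfunction $e$ therefore satisfies
\[
e(jp)+e((j-1)p)=c\,e(y_j),\qquad j=1,\dots,N,
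\]
with $c$ independent of $j$. The alternating sum of these identities is
\[
(-1)^Ne(d)=c\sum_j(-1)^je(y_j).
\]
The Robin condition forces $e(d)\ne0$. Since maxima and minima alternate, $\Sigma_+(e)\ne\Sigma_-(e)$.
\end{proof}

\begin{remark}
The ratio two is optimal under Assumption \ref{ass:family}. Let $\nu$ be the image of the measure $|U'|\,dy$ under $\Gamma_0(U)$ for $d=d_1$, and put $T(E)=\int_{s<E}(2(E-s))^{-1/2}\,d\nu(s)\ge0$. Then $T(E)=Q-E$ on $[Q-d_2,Q-d_1]$. By Abel inversion, the positive density of $\nu$ at $E_1=Q-d_1$ is a positive multiple of
\[
\int_{-\infty}^{E_1}\frac{T(E_1)-T(E)}{(E_1-E)^{3/2}}\,dE\le\frac{2(2d_1-d_2)}{\sqrt{d_2-d_1}} .
\]
\end{remark}

\subsection{Families near a given stream}
The next result applies, for instance, to the streams of constant vorticity with an interior critical level.

\begin{proposition}\label{prop:near}
Let $U_*$ be a stream of depth $d_*$ for a smooth vorticity distribution $\gamma_*$. Suppose that it has one or two critical levels, and that $U_*'(0)\neq0\neq U_*'(d_*)$. Then there is an $\ell_*>0$ with the following property. There are families satisfying Assumptions \ref{ass:family} and \ref{ass:control} on $[d_*-\ell_*,d_*]$, with the same $m$ and $Q$ as $U_*$, for which $U(\cdot\,;d_*)$ is arbitrarily close to $U_*$ in $C^2$.
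\end{proposition}
\begin{proof}
We may assume that $U_*$ has an interior maximum, which is then unique. Put $E_*=Q-d_*$. For $E$ near $E_*$, solve $U''+\gamma_*(U)=0$ downwards from the value zero, with initial speed $\sqrt{2E}$ and the same direction as $U_*$. Let $T(E)$ be the distance, near $d_*$, at which the solution reaches $m$. The function $T$ is smooth, and we need to arrange that $T(E)=Q-E$.

Near $\max U_*$ the function $\Gamma_*$ has an inverse $t(s)$, with $t'>0$. If we change the vorticity distribution there so that $t'$ becomes $t'+h$, then $T$ becomes $T+\sqrt2\mc Ah$. Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[0,\infty)$. For small $\tau>0$, put
\[
f(E)=\chi\Big(\frac{E-E_*}{\tau}\Big)(Q-E-T(E)),\qquad h=\frac{\mc Af'}{\sqrt2\,\pi}.
\]
Since $T(E_*)=Q-E_*$, the derivative $f'$ is bounded uniformly in $\tau$. Hence $|h(s)|\le C(s-E_*+\tau)_+^{1/2}$. It follows that $t'+h>0$ for $s\le E_*+\ell_*$, with $\ell_*>0$ independent of $\tau$. The new distribution has $T(E)=Q-E$ on $[E_*,E_*+\ell_*]$, which gives the family. On the range of $U(\cdot\,;d_*)$ it differs from $\gamma_*$ by $O(\tau^{1/2})$, which gives the convergence.
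\end{proof}

\section{Bores and solitary waves}\label{sec:main}

Let $V\in C^\infty([d_1,d_2])$ be positive in the interior. Suppose that each endpoint is a zero of order one or two, and that at least one of them has order two. Let $D(X)$ be a nonconstant solution of
\begin{equation}\label{eq:D}
D_X^2=V(D),\qquad D_{XX}=\tfrac12V'(D).
\end{equation}
If both zeros are double, then $D$ is a monotone \emph{front}. Otherwise it is a \emph{pulse}, which we take to be even. The double zeros are the \emph{limiting depths} of $D$.

\begin{theorem}[Existence]\label{thm:main}
Suppose that Assumptions \ref{ass:family} and \ref{ass:control} hold, let $D$ be as above, and let $r\in\N$. For every sufficiently small $\eps>0$ there is a real-analytic $\gamma\colon\R\to\R$ with bounded derivative, and a smooth solution $(\eta,\psi)$ of \eqref{eq:ww} with Bernoulli constant $Q$ and flux $m+O(\eps^r)$, such that the following hold.
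\begin{enumerate}
\item[(i)] With errors measured in $C^2$,
\[
\eta(x)=D(\eps x)+O(\eps^r),\qquad \psi(x,s\eta(x))=U\big(sD(\eps x);D(\eps x)\big)+O(\eps^2).
\]
In particular, the solution has $N$ critical layers.
\item[(ii)] As $x\to\pm\infty$, the solution converges exponentially to subcritical streams whose depths are exactly $D(\pm\infty)$.
\item[(iii)] If $D$ is a front, then $\eta_x$ never vanishes. If $D$ is a pulse, then the solution is even and $\eta_x\neq0$ for $x\ne0$.
\end{enumerate}
\end{theorem}

Propositions \ref{prop:trochoid} and \ref{prop:near} now give the results announced in the introduction.

\begin{corollary}\label{cor:main}
Each of the following waves exists for some real-analytic vorticity distribution with bounded derivative.
\begin{enumerate}
\item[(i)] For any $N\ge1$ and $0<d_1<d_2<2d_1$, a strictly monotone bore with $N$ critical layers and limiting depths $d_1$ and $d_2$.
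\item[(ii)] For the same data, a subcritical solitary wave of depression with $N$ critical layers, limiting depth $d_2$, and least depth arbitrarily close to $d_1$. Likewise, one of elevation with limiting depth $d_1$ and greatest depth arbitrarily close to $d_2$.
\item[(iii)] For $U_*$ as in Proposition \ref{prop:near} and $0<\ell\le\ell_*$, a strictly monotone bore of height $\ell$ whose deep end is arbitrarily close to $U_*$ in $C^2$. Likewise, a solitary wave of depression, with amplitude arbitrarily close to $\ell$, on a stream arbitrarily close to $U_*$.
\end{enumerate}
\end{corollary}

We prove the theorem by correcting an approximate solution with error $O(\eps^R)$, where $R$ is large. Every later step loses a power of $\eps$ that does not depend on $R$. Constants $C$ may depend on $R$, but never on $\eps$.

From now on $X=\eps x$, and $D$ is also regarded as a function of $x$. The limiting depths $d_j$ are approached at the exponential rates $\mu_j=(V''(d_j)/2)^{1/2}$ in $X$. We fix $\alpha>0$ with $2\alpha<\mu_j$ for each of them. For a pulse, all unknowns are even in $x$.

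\subsection{Approximate solutions}

\begin{lemma}\label{lem:approx}
There are $\gamma_j\in C_c^\infty(\R)$ and $\Psi_j\in C^\infty([d_1,d_2]\times[0,1])$, with $\Psi_0(d,s)=U(sd;d)$, such that
\[
\eta=D,\qquad \psi_\eps=\sum_{j=0}^R\eps^{2j}\Psi_j(D,y/D),\qquad \gamma_\eps=\sum_{j=0}^R\eps^{2j}\gamma_j
\]
satisfy the Dirichlet conditions in \eqref{eq:ww} exactly. The errors in the other two equations are $\eps^R$ times smooth functions of $(D,y/D,\eps)$.
\end{lemma}
\begin{proof}
Put $\mc D=\partial_d-(s/d)\partial_s$. By \eqref{eq:D}, the two equations for $\psi=\Psi(D,y/D)$ are
\begin{gather*}
d^{-2}\Psi_{ss}+\gamma(\Psi)+\eps^2\big(V\mc D^2+\tfrac12V'\mc D\big)\Psi=0,\\
(1+\eps^2V)\Psi_s^2=2d^2(Q-d)\quad\text{at }s=1 .
\end{gather*}
At order $\eps^{2j}$ we obtain
\[
d^{-2}\partial_s^2\Psi_j+\gamma_0'(\Psi_0)\Psi_j+\gamma_j(\Psi_0)=f_j,\qquad \Psi_j(d,1)=0,\qquad \partial_s\Psi_j(d,1)=g_j,
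\]
where $f_j$ and $g_j$ are smooth and determined by earlier terms. For each $d$ this is an initial value problem. By Green's formula, the contribution of $\gamma_j$ to $\Psi_j(d,0)$ is
\[
-\frac{1}{\partial_dU'(0;d)}\int_0^d\gamma_j(U)\,\partial_dU\,dy .
\]
Lemma \ref{lem:abel} allows us to choose $\gamma_j$ so that $\Psi_j(d,0)=0$ for every $d$.
\end{proof}

\subsection{Linearization and controls}
We flatten the domain by $\hat\psi(x,s)=\psi(x,s\eta(x))$, and let $\mc F(\eta,\hat\psi)$ be the pair formed by the residuals of the Bernoulli condition and the interior equation. As in the $\mc T$-isomorphism of \cite{Varholm}, a variation $(\dot\eta,\dot{\hat\psi})$ of the approximate solution is represented by the single function
\begin{equation}\label{eq:T}
\Phi=\dot{\hat\psi}-s\,\partial_y\psi_\eps\,\dot\eta,\qquad\text{so that}\qquad \Phi|_{s=1}=-\partial_y\psi_\eps\,\dot\eta .
\end{equation}
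The chain rule shows that the derivative of $\mc F$ is $\mc L\Phi+(0,s\dot\eta\,\partial_y\mc F_2)$, where
\[
\mc L\Phi=\big(\partial_y\psi_\eps\,(\partial_n\Phi-\sigma_\eps\Phi),\ \Delta\Phi+\gamma_\eps'(\psi_\eps)\Phi\big),\qquad
\sigma_\eps=\frac{1+\partial_y\psi_\eps\,\partial_n\partial_y\psi_\eps}{(\partial_y\psi_\eps)^2},
\]
and $\partial_n=\partial_y-D_x\partial_x$. The extra term is $O(\eps^R)$. The operator $\mc L$ corresponds to the symmetric form
\[
\mc Q(Z,Y)=\int_{\Omega_D}\big(\nabla Z\cdot\nabla Y-\gamma_\eps'(\psi_\eps)ZY\big)\,dx\,dy-\int_{y=D}\sigma_\eps ZY\,dx
\]
on functions that vanish on the bed.

It is not surjective on decaying functions, because of the wave trains. We shall compensate by adding to the interior equation a term
\begin{equation}\label{eq:controlterm}
\varphi(\psi)\big(|\nabla\psi|^2+2\Gamma(\psi)-2(Q-d_1)\big).
\end{equation}
A relabelling of the streamlines will later turn this into a change of vorticity distribution. The reason for the form \eqref{eq:controlterm} is that it can be made to vanish on both limiting streams.

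Let $B$ denote the second factor in \eqref{eq:controlterm}, evaluated at $\psi_\eps$ and $\Gamma_\eps$. It is a smooth function of $(D,s,\eps)$, and $B=2(d_1-D)+O(\eps^2)$ by \eqref{eq:energy}. If $d_1$ is a limiting depth, then $B=O(\eps^R)$ at $D=d_1$. In that case we subtract this trace from $B$, so that $B$ decays like $D-d_1$.

We use finitely many functions $\varphi_i$, and put $K_i=\varphi_i(\psi_\eps)B$.
\begin{itemize}
\item The \emph{broad} control $\varphi_0\ge0$ is a fixed nonzero smooth function with compact support in $(M_+(d_2),M_+(d_1))$.
\item The \emph{narrow} controls are $\varphi_i(t)=h_i\big((t-M_\pm(d_0))/\eps\big)$, where $h_i\in C_c^\infty(\R)$ and $\int h_i=0$. There are $2n$ of them at the maximum level, and $2n$ more at the minimum level if there is one.
\end{itemize}
To choose the $h_i$, let $x_0$ be the point where $D=d_0$, taken positive for a pulse. Put $\nu_\pm=M_\pm'(d_0)D_X(\eps x_0)\neq0$, and write $\hat h(k)=\int h(t)e^{ikt}\,dt$. For each sign, we require that the $2n$ vectors
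\begin{equation}\label{eq:basis}
\big(\hat h_i(k_l(d_0)/\nu_\pm)\big)_{l=1}^n\ \text{ form a basis of }\mathbb C^n\text{ over }\R .
\end{equation}
This is possible because the $k_l$ are distinct and positive.

Each $\varphi_i$ vanishes near the range of the stream of depth $d_2$. Hence $|K_i|\le Ce^{-2\alpha|X|}$ in all cases. The next lemma shows that a narrow control acts mainly near $x_0$, where the streamlines that carry it turn back. We write $(\cdot,\cdot)$ for the $L^2$ inner product on a vertical line.

\begin{lemma}[Narrow controls]\label{lem:narrow}
Let $K$ be a narrow control with profile $h$ and sign $\pm$, and let $e$ be one of $e_0,\dots,e_n$. Put $\zeta=\min(1+|x-x_0|,1/\eps)$, and for a pulse consider only $x\ge0$. Then
\[
\int_0^D|K|\,dy\le C\eps^{1/2}\zeta^{-1/2}e^{-2\alpha|X|},\qquad |(K,e)|\le C\eps^{1/2}\zeta^{-3/2}e^{-2\alpha|X|}.
\]
For fixed $\xi$, as $\eps\to0$,
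\[
\eps^{-1/2}(K,e)\big|_{x=x_0+\xi}\to2(d_1-d_0)\,\Sigma_\pm(e)\,J(\xi),\qquad J(\xi)=\int_\R h\big(\nu_\pm\xi-\tfrac12\gamma_0(M_\pm)t^2\big)\,dt,
\]
with the right side evaluated at $d_0$. The function $J$ is integrable, $\hat J(0)=0$, and $\hat J(k)=\kappa(k)\hat h(k/\nu_\pm)$ for $k\ne0$. Here $\kappa(k)\neq0$ does not depend on $h$.
\end{lemma}
\begin{proof}
Let $y_j$ be a critical level of the relevant type. For bounded $\xi$ and $t$,
\[
\psi_\eps(x_0+\xi,\,y_j+\eps^{1/2}t)=M_\pm(d_0)+\eps\big(\nu_\pm\xi-\tfrac12\gamma_0(M_\pm)t^2\big)+o(\eps).
\]
The extrema are nondegenerate, so for bounded $\xi$ the support of $K$ lies within $O(\eps^{1/2})$ of these levels. This gives the limit, and also the bounds when $|x-x_0|$ is bounded.

On the support of $K$, equation \eqref{eq:energy} gives $(\partial_y\psi_\eps)^2=2(d_0-D)+O(\eps)$. When $|x-x_0|$ exceeds a large constant, it follows that $(\partial_y\psi_\eps)^2\ge c\eps\zeta$ there. The support then meets each vertical in a set of length at most $C\eps^{1/2}\zeta^{-1/2}$, which proves the first bound.

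Since $\int h=0$, we have $\varphi=\eps\phi'$, where $\phi$ is bounded and supported within $O(\eps)$ of $M_\pm(d_0)$. Therefore
\[
(K,e)=-\eps\int_0^D\phi(\psi_\eps)\,\partial_y\Big(\frac{Be}{\partial_y\psi_\eps}\Big)\,dy .
\]
This gains the factor $\eps(\partial_y\psi_\eps)^{-2}\le C/\zeta$, and proves the second bound.

Up to scaling and reflection, $J$ is the convolution of $h$ with $t_+^{-1/2}$. Hence $J=O(|\xi|^{-3/2})$, and $|\kappa(k)|$ is a positive multiple of $|k|^{-1/2}$. As $\hat h(k)=O(k)$, continuity gives $\hat J(0)=0$.
\end{proof}

\subsection{Separation of modes}
We identify a function $Z$ on $\Omega_D$ with the curve $x\mapsto D^{1/2}Z(x,D\,\cdot)$ in
\[
\mc V=\{e\in H^1(0,1):e(0)=0\}.
\]
This preserves $(\cdot,\cdot)$. With $G=-D^{-1}(s\partial_s+\frac12)$, we then have
\begin{equation}\label{eq:Q}
\mc Q(Z,Y)=\int_\R\Big[(Z_x+D_xGZ,\,Y_x+D_xGY)+\mathfrak a(Z,Y)+\eps^2\mathfrak b(Z,Y)\Big]\,dx .
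\end{equation}
Here $\mathfrak a$ is the form of \eqref{eq:SL} at depth $D$, and $\mathfrak b$ is a bounded form on $\mc V$ that depends smoothly on $(D,\eps^2)$. Decompose
\[
Z=be_0+Z^\perp,\qquad Z^\perp=\sum_{l=1}^na_le_l+W,
\]
where $W$ is orthogonal to $e_0,\dots,e_n$ on each vertical. Then $\mathfrak a(W,W)\ge c\|W\|_{\mc V}^2$.

We have $\partial_xe_l+D_xGe_l=D_x\tilde e_l$, where $\tilde e_l$ is a smooth function of $D$. An integration by parts in \eqref{eq:Q} gives
\begin{equation}\label{eq:slow}
\mc Q(be_0,\tilde be_0)=\int_\R\big[b_x\tilde b_x+\eps^2(q+O(\eps^2))\,b\tilde b\big]\,dx ,
\end{equation}
where $q$ is a smooth function of $D$ alone, by \eqref{eq:D}. Put
\[
H=-\partial_X^2+q,\qquad b_*=D_X\|\partial_dU\|_{L^2}.
\]

\begin{lemma}[The slow operator]\label{lem:slow}
We have $Hb_*=0$, and $q\to\mu_j^2$ as $D$ tends to a limiting depth $d_j$.
\end{lemma}
\begin{proof}
Translation invariance and Lemma \ref{lem:approx} give $\mc L(\partial_x\psi_\eps)=O(\eps^{R+1})$. Moreover, $\eps^{-1}\partial_x\psi_\eps=b_*e_0+\eps^2p$, where $p$ is smooth in $(X,\eps)$. Test against $\tilde b(X)e_0$, with $\tilde b\in C_c^\infty(\R)$. Since $\mathfrak a(\cdot,e_0)=0$, we have $\mc Q(p,\tilde be_0)=O(\eps)$. Hence \eqref{eq:slow} yields
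\[
\eps\int(\partial_Xb_*\,\partial_X\tilde b+qb_*\tilde b)\,dX=O(\eps^3)
\]
for $R\geq4$, and so $Hb_*=0$. Finally, $q=\partial_X^2b_*/b_*\to V''(d_j)/2$ by \eqref{eq:D}.
\end{proof}

Let $\omega(X)$ be a Lipschitz function. We use the norms
\begin{gather*}
\|f\|_\omega=\|e^{\omega}f\|_{L^2(dx)},\qquad [b]_\omega=\big\||b_x|+\eps|b|\big\|_\omega,\\
|Z|^2=(Z_x,Z_x)+\|Z\|_{\mc V}^2,\qquad \|Z\|_\omega=\big\||Z|\big\|_\omega .
\end{gather*}
The spaces $H^{\pm1}_\omega$ are the Sobolev spaces with weight $e^\omega$ in the variable $X$. Thus $[b]_\omega$ is comparable to $\eps^{1/2}\|b\|_{H^1_\omega}$.

\begin{lemma}[Separation]\label{lem:sep}
Suppose that $\|Z\|_\omega<\infty$, and put
\[
\delta=\sup\{|\mc Q(Z,Y)|:\|Y\|_{-\omega}\le1\}.
\]
For small $\eps$ the following hold, with constants that depend on $\omega$ only through its Lipschitz constant.
\begin{enumerate}
\item[(i)] $\|W\|_\omega\le C(\delta+\eps\|Z\|_\omega)$.
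\item[(ii)] $\eps^{1/2}\|Hb\|_{H^{-1}_\omega}\le C(\eps^{-1}\delta+\eps\|Z^\perp\|_\omega+\eps^2\|Z\|_\omega)$.
\item[(iii)] There are functions $z\colon\R\to\mathbb C^n$ and $\rho\ge0$, with $\operatorname{Re}z_l=k_la_l$, such that
\begin{gather*}
|\partial_xz_l-ik_lz_l|\le C|D_x||z|+\rho,\qquad \|\rho\|_\omega\le C(\delta+\eps^2\|Z\|_\omega+\eps[b]_\omega),
\end{gather*}
and $|z|+\rho$ is comparable to $|a|+|a_x|+\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $Y$ is orthogonal to $e_l$ on every vertical, then $(Y_x,e_l)=-(Y,\partial_xe_l)$. Hence
\begin{equation}\label{eq:orth}
|(Y_x+D_xGY,e_l)|\le C|D_x|\,\|Y\|_{\mc V}.
\end{equation}
Take $Y=e^{2\omega}W$. By \eqref{eq:Q} and \eqref{eq:orth},
\[
|\mc Q(Z-W,Y)|\le C\eps\|Z\|_\omega\|W\|_\omega,\qquad \mc Q(W,Y)\ge(c-C\eps)\|W\|_\omega^2 .
\]
This proves (i).

If $Y$ is orthogonal to $e_0$, then
\[
\mc Q(be_0,Y)=\int\big[(b_xe_0+bD_x\tilde e_0,\,Y_x+D_xGY)+\eps^2b\,\mathfrak b(e_0,Y)\big]\,dx .
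\]
Apply \eqref{eq:orth} to the term with $b_x$, and integrate the term $bD_x(\tilde e_0,Y_x)$ by parts. The result is the integral of a linear functional of $Y(x)$ that is bounded by
\begin{equation}\label{eq:couple}
C\eps(|b_x|+\eps|b|)\,\|Y\|_{\mc V}.
\end{equation}
Now test $Z$ against $\tilde be_0$. Using \eqref{eq:slow}, the symmetric version of \eqref{eq:couple}, and $\|\tilde be_0\|_{-\omega}\le C\eps^{-1}[\tilde b]_{-\omega}$, we obtain (ii).

Finally, test against $\tilde ae_l$. The functional $\tilde a\mapsto\mc Q(Z,\tilde ae_l)$ can be written as $\int(f\tilde a_x+g\tilde a)\,dx$, with $\|f\|_\omega+\|g\|_\omega\le C\delta$. Using \eqref{eq:Q}, \eqref{eq:orth} and \eqref{eq:couple}, we find
\[
\int\big[(\partial_xa_l+F_l)\tilde a_x+(F_l^\sharp-k_l^2a_l)\tilde a\big]\,dx=0,\qquad |F_l|+|F^\sharp_l|\le C|D_x|(|a|+|a_x|)+\rho .
\]
Here $\rho$ is a constant multiple of $\eps|W|+\eps^2|Z|+\eps(|b_x|+\eps|b|)$ plus the sum of the functions $|f|+|g|$. Its norm is as stated, by (i). Put $z_l=k_la_l-i(\partial_xa_l+F_l)$. Since $|\partial_xk_l|\le C|D_x|\le C\eps$, this proves (iii), after enlarging $\rho$ by a constant factor.
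\end{proof}

\subsection{Verification of surjectivity}
Put $w=\cosh(\alpha X)$ and $\langle K,Z\rangle=\int_\R(K,Z)\,dx$. The following estimate concerns the adjoint problem, so $Z$ is allowed to grow.

\begin{proposition}[Adjoint estimate]\label{prop:adjoint}
Let $\omega=-\log w$. For all sufficiently small $\eps$, and all $Z$ with $\|Z\|_\omega<\infty$ (even, if $D$ is a pulse),
\[
\|Z\|_\omega\le\eps^{-3}\Big(\delta+\sum_i|\langle K_i,Z\rangle|\Big).
\]
\end{proposition}
\begin{proof}
We omit the subscript $\omega$. If the claim fails, then along a sequence $\eps\to0$ there are functions $Z$ with
\[
\|Z\|=\eps^{-1/2},\qquad \delta+\sum_i|\langle K_i,Z\rangle|\le\eps^{5/2}.
\]

\emph{Step 1: sizes of the components.} Lemma \ref{lem:sep}(i) gives $\|W\|\le C\eps^{1/2}$. By Lemma \ref{lem:slow} and $\alpha<\mu_j$, the operator $H\colon H^1_\omega\to H^{-1}_\omega$ is Fredholm, with kernel spanned by $b_*$. The number
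\[
\beta=\int bb_*\,dX\Big/\int b_*^2\,dX
\]
is bounded. For a pulse it vanishes, because $b_*$ is odd. Lemma \ref{lem:sep}(ii) now gives
\begin{equation}\label{eq:b}
[b-\beta b_*]\le C(\eps^{3/2}+\eps\|Z^\perp\|).
\end{equation}
In particular $[b]\le C\eps^{1/2}$. Therefore $|b|\le Cw$, and $b(x_0+\xi)-b(x_0)\to0$ for each $\xi$. It also follows that $\|\rho\|\le C\eps^{3/2}$.

The integral $\int|D_x|\,dx$ is bounded, so Gronwall's inequality gives
\begin{equation}\label{eq:gronwall}
|z(x)|\le C|z(x')|+C\Big|\int_{x'}^x\rho\Big|
\end{equation}
for all $x$ and $x'$. Since $|x_0|\le C/\eps$, the Cauchy--Schwarz and Young inequalities yield
\[
\Big|\int_{x_0}^x\rho\Big|\le C\eps w(x),\qquad \Big\|\int_{x_0}^{x}\rho\Big\|\le C\eps^{-1}\|\rho\|\le C\eps^{1/2}.
\]
Take $x=x_0$ in \eqref{eq:gronwall} and average over $|x'|\le1/\eps$. As $\|z\|\le C\eps^{-1/2}$, this shows that $z(x_0)$ is bounded. Consequently
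\begin{equation}\label{eq:z}
|z|\le Cw,\qquad \|Z^\perp\|\le C\eps^{-1/2}|z(x_0)|+C\eps^{1/2}.
\end{equation}
Passing to a subsequence, we may assume that $b(x_0)\to b^0$ and $z(x_0)\to z^0$. By Lemma \ref{lem:sep}(iii),
\[
a_l(x_0+\xi)\to k_l^{-1}\operatorname{Re}\big(z^0_le^{ik_l\xi}\big),
\]
where $k_l$ is now evaluated at $d_0$.

\emph{Step 2: the narrow controls force $z^0=0$.} Let $K_i$ be a narrow control. For a pulse we integrate over $x>0$ only, which halves the pairing. The first bound in Lemma \ref{lem:narrow}, together with $\mc V\subset L^\infty$, gives
\[
|\langle K_i,W\rangle|\le C\eps^{1/2}|\log\eps|^{1/2}\|W\|=o(\eps^{1/2}).
\]
For the remaining components of $Z$ we use the second bound. It shows that $\eps^{-1/2}|(K_i,Z-W)|$ is at most
\[
C(1+|x-x_0|)^{-3/2}+C\eps^{3/2}e^{-\alpha|X|}.
\]
The last term has integral $O(\eps^{1/2})$. We may therefore pass to the limit in $\eps^{-1/2}\langle K_i,Z\rangle\to0$, and obtain
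\[
\Sigma_\pm(e_0)\,b^0\hat J_i(0)+\sum_{l=1}^n\frac{\Sigma_\pm(e_l)}{k_l}\operatorname{Re}\big(z_l^0\hat J_i(k_l)\big)=0 .
\]
The first term vanishes. By \eqref{eq:basis} and the formula for $\hat J_i$, we conclude that $\Sigma_\pm(e_l)z_l^0=0$ for every $l$ and both signs. Assumption \ref{ass:control} gives $z^0=0$. Then \eqref{eq:z} and \eqref{eq:b} show that
\begin{equation}\label{eq:last}
\|Z-\beta b_*e_0\|=o(\eps^{-1/2}).
\end{equation}
For a pulse this is already a contradiction.

\emph{Step 3: the broad control forces $\beta\to0$.} Let $D$ be a front. Let $\phi$ be the primitive of $\varphi_0$ with $\phi(0)=0$, and put $I(d)=\int_0^d\phi(U)\,dy$. Then $I\ge0$, $I\not\equiv0$ and $I(d_2)=0$. Since $b_*e_0=D_X\partial_dU$,
\[
\eps\,\langle K_0,b_*e_0\rangle\to\pm\int_{d_1}^{d_2}2(d_1-d)I'(d)\,dd=\pm2\int_{d_1}^{d_2}I(d)\,dd\neq0 .
\]
On the other hand, \eqref{eq:last} gives $\langle K_0,Z-\beta b_*e_0\rangle=o(\eps^{-1})$. Hence $\beta\to0$. Then $\|Z\|=o(\eps^{-1/2})$ by \eqref{eq:last}, which is a contradiction.
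\end{proof}

We now choose the spaces for the nonlinear problem. Let $\mc C^k_0$ consist of the functions on $\R\times[0,1]$, or on $\R$, for which
\[
\|f\|^2=\sum_{j\in\mathbb Z}w(j)^2\|f\|^2_{C^{k,1/2}(\{j\le x\le j+2\})}<\infty ,
\]
with $w$ regarded as a function of $x$. Fix smooth cutoffs $\chi_\pm(x)=\chi_+(\pm x)$ that equal one near $\pm\infty$ and zero near $\mp\infty$. Let $\mc C^k$ be the space of sums $\chi_-f_-+\chi_+f_++f_0$, where $f_0\in\mc C_0^k$ and the limits $f_\pm$ are $C^{k,1/2}$ functions of $s$ alone. These spaces are Banach algebras, uniformly in $\eps$. Smooth functions of $(D,s)$ belong to $\mc C^k$, with norm $O(\eps^{-1/2})$.

Let $\mc X$ consist of those $\Phi\in\mc C^3$ that vanish at $s=0$, and whose limits also vanish at $s=1$. By \eqref{eq:T}, this means that $\dot\eta\in\mc C_0^3$, so the limiting depths are held fixed. Let $\mc Y=\mc C^2\times\mc C^1$. For each limiting depth $d_j$, use Lemma \ref{lem:abel} to choose $\gamma^j\in C_c^\infty(\R)$ such that $\int\gamma^j(U)\partial_dU\,dy$ equals one at $d_j$ and zero at the other endpoint.

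\begin{proposition}[Surjectivity]\label{prop:onto}
The operator
\[
\mc M(\Phi,c,c^\sharp)=\mc L\Phi+\Big(0,\ \sum_ic_iK_i+\sum_jc^\sharp_j\gamma^j(\psi_\eps)\Big),
\]
defined for $\Phi\in\mc X$, has a linear right inverse on $\mc Y$ of norm at most $C\eps^{-p}$. The exponent $p$ does not depend on $R$.
\end{proposition}
\begin{proof}
We first solve the equations at $x=\pm\infty$, where the $K_i$ vanish. At each limiting depth, the data determine the limit of $\Phi$ through an initial value problem from $s=1$. The conditions at $s=0$ form a linear system for $c^\sharp$. As in Lemma \ref{lem:approx}, its matrix tends to an invertible diagonal matrix when $\eps\to0$. After subtracting the contribution of these solutions, multiplied by $\chi_\pm$, we are left with data $(f_1,f_2)\in\mc C_0^2\times\mc C_0^1$. Their norm has grown by at most a fixed power of $1/\eps$.

The weak form of the remaining problem is
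\[
\mc Q(\Phi,Z)-\sum_ic_i\langle K_i,Z\rangle=\int_{y=D}\frac{f_1Z}{\partial_y\psi_\eps}\,dx-\langle f_2,Z\rangle
\]
for all $Z$ with $\|Z\|_{-\log w}<\infty$. The left side defines a bounded operator between Hilbert spaces, acting on pairs $(\Phi,c)$ with $\|\Phi\|_{\log w}<\infty$. Proposition \ref{prop:adjoint} says that its adjoint is bounded below by a constant times $\eps^3$. It therefore has a right inverse of norm $O(\eps^{-3})$.

The coefficients of $\mc L$ are uniformly smooth. Local regularity theory and the Schauder estimates for Dirichlet and oblique boundary conditions \cite[Chapters 6 and 8]{GT} thus bound the $C^{3,1/2}$ norm of $\Phi$ on each cell. The bound is in terms of the $L^2$ norm of $\Phi$ and the norms of the data on a slightly larger cell. Summing with the weights $w(j)^2$ completes the proof.
\end{proof}

\subsection{The nonlinear problem}

\begin{proof}[Proof of Theorem \ref{thm:main}, except for the sign of $\eta_x$]
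Convolve $\gamma_\eps$, $\gamma^j$ and $\varphi_i$ with a narrow Gaussian. This gives real-analytic Schwartz functions $\tilde\gamma$, $\tilde\gamma^j$ and $\tilde\varphi_i$, which we take within $\eps^R$ of the originals in $C^6$. Put
\[
g=\tilde\gamma+\sum_jc_j^\sharp\tilde\gamma^j,\qquad \varphi=\sum_ic_i\tilde\varphi_i .
\]
Consider the boundary conditions in \eqref{eq:ww}, together with the equation
\begin{equation}\label{eq:controlled}
\Delta\psi+g(\psi)+\varphi(\psi)\big(|\nabla\psi|^2+2\tilde\Gamma(\psi)-2(Q-d_1)\big)=0 .
\end{equation}
We flatten the domain, and represent the deviation from $(D,\psi_\eps)$ by $\Phi\in\mc X$ through the linear isomorphism \eqref{eq:T}. The problem becomes $\mc G(\Phi,c,c^\sharp)=0$, where $\mc G$ takes values in $\mc Y$. After increasing $p$, independently of $R$, we have
\[
\|\mc G(0)\|+\|\mc G'(0)-\mc M\|\le C\eps^{R-p},
\]
and $\|\mc G''\|\le C\eps^{-p}$ on the ball of radius $\eps^p$.

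Let $\mc R$ be the right inverse from Proposition \ref{prop:onto}, and let $R>4p$. The map $f\mapsto f-\mc G(\mc Rf)$ is then a contraction of a ball in $\mc Y$ of radius $C\eps^{R-p}$, because its derivative there is $O(\eps^{R-4p})$. Its fixed point gives a solution with
\[
\|(\Phi,c,c^\sharp)\|\le C\eps^{R-2p}.
\]

It remains to relabel the streamlines. Define
\[
F(t)=\int_0^t\exp\Big(\int_0^\tau\varphi\Big)\,d\tau .
\]
This is an analytic diffeomorphism of $\R$ with $F(0)=0$, $F'(0)=1$ and $F''=\varphi F'$. By \eqref{eq:controlled}, the function $F(\psi)$ solves $\Delta F(\psi)+\gamma(F(\psi))=0$, where
\[
\gamma(F(t))=F'(t)\Big(g(t)+2\varphi(t)\big(\tilde\Gamma(t)-Q+d_1\big)\Big).
\]
This $\gamma$ is real analytic on $\R$ and has bounded derivative. The conditions on the surface are unchanged, and the flux becomes $F(m)$.

For large $R$, the map $F$ is within $O(\eps^{r+2})$ of the identity in $C^3$ on bounded sets. Parts (i) and (ii) follow, the subcriticality being a consequence of Lemma \ref{lem:spectrum}. The solution is smooth by elliptic regularity, since it has no stagnation points on the surface.
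\end{proof}

\section{Properties of the waves}\label{sec:prop}

Part (i) of the theorem determines the sign of $\eta_x$ only where $D_X$ is not too small. The tails require a separate argument.

\begin{proof}[Proof that $\eta_x\ne0$]
Take $r\geq3$, and let $X_*$ be a large constant. For $|X|\le X_*$ the claim follows from (i). Near the centre of a pulse we also use evenness and $D_{XX}(0)\neq0$. By reflection, it suffices to consider a point $x_1$ with $X_1=\eps x_1\ge X_*$.

Differentiate the flattened problem \eqref{eq:controlled} with respect to $x$, and let $Z\in\mc C_0^2$ correspond to $(\eta_x,\hat\psi_x)$ through \eqref{eq:T}. Then $Z\not\equiv0$. For large $R$, the norm of $\mc LZ$ on each cell is at most $C\eps^3$ times the $C^{2,1/2}$ norm of $Z$ on that cell. Fix $\kappa>1+\alpha+\sup|q|$, and use the weight
\[
\omega(X)=\begin{cases}\alpha(X-X_1),&X\ge X_1,\\ \kappa(X-X_1),&X\le X_1.\end{cases}
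\]
We again omit the subscript on the norms. Summing the local Schauder estimates shows that the weighted sum of the local $C^{2,1/2}$ norms of $Z$ is at most $C\|Z\|$. In particular, $\delta\le C\eps^3\|Z\|$.

Since $z$ tends to zero along a sequence $x'\to\infty$, inequality \eqref{eq:gronwall} gives $|z(x)|\le C\int_x^\infty\rho$. As $\omega'\ge\alpha$, it follows that $\|z\|\le C\eps^{-1}\|\rho\|$. Lemma \ref{lem:sep} now yields $\|Z^\perp\|\le C(\eps\|Z\|+[b])$. Combining this with $\|Z\|\le C(\|Z^\perp\|+\eps^{-1}[b])$, we get
\[
\|Z^\perp\|\le C[b],\qquad \|Z\|\le C\eps^{-1}[b],\qquad \|Hb\|_{H_\omega^{-1}}\le C\eps\|b\|_{H^1_\omega}.
\]

We also have, uniformly in $X_1\ge X_*$,
\[
\|b\|_{H^1_\omega}\le C\big(|b(x_1)|+\|Hb\|_{H^{-1}_\omega}\big).
\]
To the right of $X_1$ this is the weighted energy estimate for the Dirichlet problem, which is coercive because $q>2\alpha^2$ there. To the left it follows from Gronwall's inequality and the choice of $\kappa$. For small $\eps$ we conclude that
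\[
[b]+\|Z^\perp\|\le C\eps^{1/2}|b(x_1)|,\qquad \|Z\|\le C\eps^{-1/2}|b(x_1)| .
\]
In particular $b(x_1)\ne0$.

On a fixed neighbourhood of $x=x_1$, the function $Z/b(x_1)-e_0$ is therefore $O(\eps^{1/2})$ in $H^1$. It is bounded in $C^{2}$ by the local Schauder estimate, so it tends to zero uniformly. Since $e_0$ does not vanish on the surface, neither does $Z(x_1,\cdot)$. By \eqref{eq:T}, this means that $\eta_x(x_1)\ne0$.
\end{proof}

The streamline pattern can be read off from Theorem \ref{thm:main}(i). Along each curve where $\psi_y=0$, the stream function equals $M_\pm(D)+O(\eps^2)$. Consider the streamlines whose values lie strictly between $M_\pm(d_1)$ and $M_\pm(d_2)$. In a bore, they arrive from the shallow side, turn around, and return to it. Their momentum is what balances the greater hydrostatic pressure on the deep side. In a solitary wave of depression they are closed, and form $N$ long vortices stacked beneath the trough.

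Finally, we note the limits of the result. The waves have large amplitude but small slope. The vorticity distribution is constructed together with the wave, and some restriction on it is necessary, since there are no bores with constant vorticity \cite{HW}. We do not know whether there are bores whose depths have ratio two or more.

\end{document}
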